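\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\WP{{\mathbf{WP}}}
\def\HWP{{\mathbf{HWP}}}
\def\Z{{\mathbb{Z}}}
\DeclareMathOperator{\Mon}{Mon}

\title{The word problem for monoids with two relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Thue systems with two relations, the case lying between Matiyasevich's undecidable system with three relations and the open one-relation problem. We show that the word problem in any finitely presented quotient of a free group (the \emph{hereditary word problem} of Myasnikov, Nikolaev and Ushakov) can be carried by a single monoid relation, once one fixed relation of length $16$ is imposed.

The main result is that there is a monoid $\Mon\langle x,y\mid W=1,\ V=1\rangle$ with undecidable word problem. Moreover, every finitely presented group embeds in a monoid of this form, always with the same word $W$. It follows that there is also a semigroup with two relations and undecidable word problem.
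\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Markov and Post proved in 1947 that the word problem for Thue systems is undecidable, and it has been asked ever since how few relations suffice. In 1967 Matiyasevich \cite{Mat} brought the number down to three. For one relation the problem is open. To our knowledge, the literature has not decided the remaining case of two relations. In this paper we settle that case.

\subsection{Relators as data for two homomorphisms}

The \emph{hereditary word problem} $\HWP(G)$ of \cite{MNU} asks whether a given element of a group $G$ becomes trivial modulo a given finite set $R$. Myasnikov, Nikolaev and Ushakov reduce it to a single equation between two homomorphisms from a free group to $G$. The two homomorphisms agree on one part of the basis and differ by the elements of $R$ on the other, much as in Mihailova's construction \cite{Mih}. Thus the number of relators affects the data, but not the number of equations.

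Our argument resembles this reduction, with a defining relation in the role of the equation. We construct two homomorphisms from a free group to a monoid. The first ignores $R$, while the second contains all of $R$, spread out along one long word. A single relation forces them to coincide (Lemma \ref{le:equalizer}). This has two consequences. It produces infinitely many commuting subgroups, whatever $R$ is. It also produces an identity in which the elements of $R$ occupy different commuting subgroups, so that they can be separated again.

\subsection{Results}

Let
\[
W=(xy)^2(yx)(xy)^2(yx)^3 .
\]
We prove in Section \ref{se:main} that for every finitely presented group $G$ there is a word $V\in\{x,y\}^*$ such that $G$ embeds in
\[
\Mon\langle x,y\mid W=1,\ V=1\rangle .
\]
In particular, some monoid with two generators and two relations has undecidable word problem. We deduce the same conclusion for a semigroup with three generators and two relations. If ``two relations'' can be lowered at all, it can only be through the one-relation problem, about which we prove nothing here.

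The monoids above turn out to be groups. However, a bound on the number of group relators does not give the same bound for monoid relations, because invertibility of the generators has to be paid for. For example, the free group of rank two is the monoid $\Mon\langle a,b,c\mid abcba=1\rangle$, so a group with two generators and $n$ relators is a monoid with $n+1$ relations. For $n=2$ this only recovers Matiyasevich's number. In our construction the relation $W=1$ does two jobs: it provides the inverses, and it provides the one commutation from which all the others are derived.

Section \ref{se:thue} defines the monoids. Sections \ref{se:equalizer} and \ref{se:HWP} derive consequences of the two relations. Section \ref{se:action} constructs an action showing that these consequences do not collapse the monoid. Besides standard facts on amalgams and HNN extensions \cite{LS}, the embedding theorem uses only one outside result, a theorem of Schupp stated in Section \ref{se:main}.

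\section{Thue systems}\label{se:thue}

\subsection{The classical problem}

Let $M=\Mon\langle A\mid u_1=v_1,\dots,u_n=v_n\rangle$, where $A$ is a finite alphabet and $u_i,v_i\in A^*$.

\medskip
\noindent{\bf The word problem $\WP(M)$:} Given $u,v\in A^*$, decide whether they represent the same element of $M$.

\medskip
The history of the undecidable examples is told in \cite{AD}. Three is also the number of rules in the undecidable semi-Thue systems of Matiyasevich and S\'enizergues \cite{MS}. In the positive direction, Adian \cite{Adian} showed that $\WP(M)$ is decidable for one relation of the form $u=1$; see \cite{NB} for the other known one-relation cases. Hence two is the least possible number of relations of the form used here. For groups, Borisov's example \cite{Borisov} with twelve relators was recently improved to nine by Kegel, Li and Ren \cite{KLR}. Both of these are built on Matiyasevich's three relations. Our argument does not use them.

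Several of our tools have precedents. One-relation monoids that are groups were studied by Perrin and Schupp \cite{PS}. The relation $[a,a^\tau]=1$ was exploited for undecidability by Gray \cite{Gray}, and positive relators with a similar effect by Foniqi, Gray and Nyberg-Brodda \cite{FGN}. Making several commutation relations conjugate under one letter is also a step in \cite{KLR}. Deriving infinitely many commutations from finitely many goes back to Baumslag \cite{Baumslag} and to the finite presentation of Thompson's group $F$. Placing several elements in distant coordinates of one element is the device of B.~H.~Neumann and H.~Neumann \cite{NN}.

\subsection{The first relation}

In a group we write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. All actions are on the right.

\begin{lemma}\label{le:W}
The monoid $M_0=\Mon\langle x,y\mid W=1\rangle$ is a group. Put $a=(yx)^2$ and $\tau=y$. Then $[a,a^\tau]=1$ in $M_0$.
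\end{lemma}

\begin{proof}
We have $W=xUx$, where $U=yxyyxxyxyyxyxy$. Thus $x$ has a left and a right inverse, so it is invertible, and so is $U=x^{-2}$. Since $U$ begins and ends with $y$, the letter $y$ is invertible too.

Put $c=yx$. Then $a=c^2$ and $a^\tau=(xy)^2$, so the relation $W=1$ reads
\begin{equation}\label{eq:W}
a^\tau c\, a^\tau c^3=1 .
\end{equation}
Hence $c^2=(a^\tau c)^{-2}$ commutes with $a^\tau c$ and with $c$, and therefore with $a^\tau$.
\end{proof}

The proof gives positive words for the inverses: $x^{-1}=Ux$ and $y^{-1}=U_1x^2$, where $U=yU_1$. From now on $a_i=a^{\tau^i}$ for $i\in\Z$. By Lemma \ref{le:W},
\begin{equation}\label{eq:path}
[a_i,a_{i+1}]=1\qquad(i\in\Z).
\end{equation}

\subsection{The second relation}

For two elements $p,q$ of a group put
\begin{equation}\label{eq:ps}
p_j=p^{q^j},\qquad s_j=p_j^{-1}p_{j+1}=[p,q]^{q^j}\qquad(j\in\Z).
\end{equation}
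Let $F$ be a free group of rank two, and let $R=(r_1,\dots,r_n)$ be a finite tuple of elements of $F$. Define a group word in two variables by
\[
\rho(p,q)=r_1(s_6,s_7)\,r_2(s_{12},s_{13})\cdots r_n(s_{6n},s_{6n+1}).
\]
Let $V_R\in\{x,y\}^*$ be a positive word that represents the element
\begin{equation}\label{eq:V}
\rho(a_{-2},a_0)\;a_{-2}\,a_0\,a_2\,a_{-1}\,a_1
\end{equation}
of $M_0$. It is obtained by writing \eqref{eq:V} in $x^{\pm1},y^{\pm1}$ and substituting the positive words for the inverses. Put
\[
M_R=\Mon\langle x,y\mid W=1,\ V_R=1\rangle .
\]
This is the quotient of the group $M_0$ by the normal closure of \eqref{eq:V}, so we may calculate in it as in any group.

\section{Equalizers and commutation}\label{se:equalizer}

In this section and the next we work in $M_R$. We fix $p=a_{-1}$ and $q=a_1$, and use the notation \eqref{eq:ps}. Put
\[
t=\bigl(\rho(a_{-2},a_0)\,a_{-2}\,a_0\bigr)^{-1}.
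\]
The second relation says that $t$ has two descriptions:
\begin{equation}\label{eq:t}
t\in\langle a_{-2},a_0\rangle,\qquad t=a_2\,p\,q .
\end{equation}

\subsection{Two homomorphisms that coincide}

Define homomorphisms $\phi,\psi$ from the free group with basis $z_0,z_1,\dots$ to $M_R$ by
\[
\phi(z_j)=a_0^{\,a_2^{-j}},\qquad \psi(z_j)=a_0^{\,t^{-j}} .
\]
The tuple $R$ enters the definition of $\psi$ only. The next lemma says that their equalizer is the whole free group.

\begin{lemma}\label{le:equalizer}
For every $j\ge0$ we have $a_0^{\,a_2^{-j}}=a_0^{\,t^{-j}}$, and this element commutes with $a_{-1}$ and $a_1$.
\end{lemma}

\begin{proof}
Let $C=\langle p,q\rangle$. By \eqref{eq:path} and \eqref{eq:t} we have $p^t=p$ and $q^t=q^{pq}$. Hence $C^{t^j}\le C$ for all $j\ge0$. Since $a_0$ centralizes $C$, it centralizes $C^{t^j}$. In other words, $\psi(z_j)$ centralizes $C$. Therefore
\[
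\psi(z_{j+1})=\psi(z_j)^{(pq)^{-1}a_2^{-1}}=\psi(z_j)^{a_2^{-1}},
\]
and $\psi(z_j)=\phi(z_j)$ follows by induction.
\end{proof}

\subsection{Two consequences}

We now conjugate Lemma \ref{le:equalizer} by $\tau^{-1}$ and by $\tau$. The first gives relations that do not depend on $R$.

\begin{lemma}\label{le:commute}
We have $[p_i,s_j]=1$ whenever $i<j$, and $[s_i,s_j]=1$ whenever $|i-j|\ge2$.
\end{lemma}

\begin{proof}
Conjugating Lemma \ref{le:equalizer} by $\tau^{-1}$ shows that for $i\le0$ the element $p_i$ commutes with $a_{-2}$ and $a_0$, hence with $t$. It follows that $t^q$ commutes with $p_i$ for $i\le1$. Since $a_2$ commutes with $q$,
\[
t^{-1}t^q=(pq)^{-1}(pq)^q=q^{-1}[p,q]\,q=s_1 .
\]
Thus $s_1$ commutes with $p_i$ for $i\le0$, and conjugation by $q^{j-1}$ gives the first assertion. The second follows from it, because $s_i\in\langle p_i,p_{i+1}\rangle$.
\end{proof}

For $g\in M_R$ write $g^{(j)}=g^{q^j}$, and put
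\[
D(g)=\bigl(g^{(-1)}\bigr)^{-1}\,g^{-1}\,g^{(1)}\,g\,\bigl(g^{(1)}\bigr)^{-2}\,g^2 .
\]
What matters about this word is that it involves only $g^{(-1)},g,g^{(1)}$, and that $g^{(-1)}$ occurs exactly once.

\begin{lemma}\label{le:transport}
The element $f=\rho(p,q)\,p$ satisfies $D(f)=1$.
\end{lemma}

\begin{proof}
Put $z=fq$, so that $t^\tau=z^{-1}$. For $j\ge0$, Lemma \ref{le:equalizer} conjugated by $\tau$ gives
\[
(p_{-j})^{\tau^2}=a_1^{\,a_3^{-j}}=a_1^{\,(t^\tau)^{-j}}=q^{z^j}.
\]
By Lemma \ref{le:commute}, the element $s_{-1}=p_{-1}^{-1}p_0$ commutes with $p_{-2}$. Conjugating by $\tau^2$, we see that $(q^z)^{-1}q$ commutes with $q^{z^2}$. Conjugating further by $z^{-2}$, we see that $q$ commutes with
\[
z\,q^{-1}z\,q\,z^{-2}=f^2\,qf^{-1}q^{-1}\,f^{-1}=f^2\bigl(f^{(-1)}\bigr)^{-1}f^{-1}.
\]
So this element equals its conjugate by $q$:
\[
f^2\bigl(f^{(-1)}\bigr)^{-1}f^{-1}=\bigl(f^{(1)}\bigr)^2f^{-1}\bigl(f^{(1)}\bigr)^{-1}.
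\]
Solving for $f^{(-1)}$ gives $f^{(-1)}=f^{-1}f^{(1)}f\,(f^{(1)})^{-2}f^2$, as required.
\end{proof}

\section{The hereditary word problem and the second relation}\label{se:HWP}

We show that the single relation $V_R=1$ imposes each element of $R$ separately, up to a central element. Let $E=\langle s_j: j\in\Z\rangle\le M_R$, and let $Z$ be the center of $E$. Both subgroups are normalized by $q$.

\begin{proposition}\label{pr:central}
For $k=1,\dots,n$ we have $r_k(s_1,s_2)\in Z$.
\end{proposition}

\begin{proof}
Put $h_k=r_k(s_{6k},s_{6k+1})$, so that $f=h_1\cdots h_n\,p$.

\medskip
\noindent{\bf Claim 1.} $D(h_k)\in Z$ for every $k$.

\medskip
Consider the subgroups
\[
E_0=\langle p_{-1},p_0,p_1\rangle,\qquad E_k=\langle s_{6k-1},s_{6k},s_{6k+1},s_{6k+2}\rangle\quad(1\le k\le n).
\]
They commute pairwise by Lemma \ref{le:commute}. For $|j|\le1$ we have $p^{(j)}\in E_0$ and $h_k^{(j)}\in E_k$. Hence Lemma \ref{le:transport} gives
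\begin{equation}\label{eq:split}
D(h_1)\cdots D(h_n)\,D(p)=D(f)=1,
\end{equation}
where $D(h_k)\in E_k$ and $D(p)\in E_0$.

Fix $k\ge1$ and $j\in\Z$. If $j<6k-2$ or $j>6k+3$, then $s_j$ centralizes $E_k$. If $6k-2\le j\le6k+3$, then $s_j$ centralizes $E_l$ for every $l\ne k$, including $l=0$. In this case $s_j$ commutes with all the factors in \eqref{eq:split} other than $D(h_k)$, and therefore with $D(h_k)$ as well. This proves Claim 1.

\medskip
\noindent{\bf Claim 2.} If $h\in E$ and $D(h)\in Z$, then $h\in Z$.

\medskip
The hypothesis gives $h^{(-1)}\in\langle h,h^{(1)}\rangle Z$. Conjugating by powers of $q$, we get $h^{(i-1)}\in\langle h^{(i)},h^{(i+1)}\rangle Z$ for all $i$. By induction,
\[
h\in\langle h^{(N)},h^{(N+1)}\rangle Z\qquad\text{for every }N\ge0 .
\]
Fix $j$. If $N$ is large, then $h^{(N)}$ and $h^{(N+1)}$ are words in the elements $s_i$ with $i\ge j+2$, so they commute with $s_j$. Hence $h$ commutes with $s_j$. This proves Claim 2.

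\medskip
Thus $h_k\in Z$. Since $r_k(s_1,s_2)=h_k^{(1-6k)}$, the proposition follows.
\end{proof}

\section{An action on five stacks}\label{se:action}

It remains to show that $\langle s_1,s_2\rangle$ does not collapse further. The action below is a labelled version of Houghton's group on five rays \cite{Houghton}. It is modelled on the braided Houghton groups (see \cite{GLU}), with all but three strands forgotten. We use no results about those groups.

Throughout this section $Q$ is a group with two elements $\sigma_1,\sigma_2$ such that $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$. Put
\[
b_1=1,\qquad b_2=\sigma_1,\qquad b_3=\delta=\sigma_1\sigma_2 .
\]
Then $\delta\sigma_1\delta^{-1}=\sigma_2$.

\subsection{The moves}

Order $\Omega=\{0,1,2,3,4\}\times\{1,2,\dots\}$ lexicographically. We call $\{k\}\times\{1,2,\dots\}$ \emph{stack} $k$, and $(k,1)$ its \emph{top}. Stack numbers are read modulo $5$. Let $\mu_k$ be the permutation of $\Omega$ given by
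\[
(k,1)\mapsto(k+1,1),\qquad (k,i+1)\mapsto(k,i),\qquad (k+1,i)\mapsto(k+1,i+1)\qquad(i\ge1),
\]
and fixing the other three stacks. Picture a token at each point of $\Omega$. Then $\mu_k$ moves the top token of stack $k$ to the top of stack $k+1$. All other tokens stay in their stacks and keep their relative order.

Let $X$ be the set of pairs $(\beta,\Delta)$, where $\beta\in Q$ and $\Delta$ is a $3$-element subset of $\Omega$. We call the tokens in $\Delta$ \emph{marked}. Each marked token has a \emph{rank} $1$, $2$ or $3$ in $\Delta$. Define permutations $m_k$ of $X$ by
\[
(\beta,\Delta)\,m_k=(\beta\, c_k(\Delta),\ \Delta\mu_k),
\]
where the \emph{label} $c_k(\Delta)$ is given by the following rule.
\begin{itemize}
\item[$(*)$] If the moved token is not marked, the label is $1$. If it is marked and its rank changes from $i$ to $j$, the label is $b_i^{-1}b_j$.
\end{itemize}
The same rule describes $m_k^{-1}$. Note that the labels of consecutive moves of one token telescope.

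Let $\nu(\Delta)$ be the number of marked tokens in stack $4$, and let $\varrho$ be the permutation $(k,i)\mapsto(k+1,i)$ of $\Omega$. Define a permutation $T$ of $X$ by
\[
(\beta,\Delta)\,T=(\beta\,\delta^{-\nu(\Delta)},\ \Delta\varrho).
\]

\begin{lemma}\label{le:moves}
The following hold for all $k$ modulo $5$:
\begin{itemize}
\item[1)] $m_k^T=m_{k+1}$;
\item[2)] $m_km_{k+1}m_{k+2}m_{k+3}m_{k+4}=1$;
\item[3)] $\langle m_k,m_{k+2}\rangle$ is free abelian of rank two.
\end{itemize}
\end{lemma}

\begin{proof}
1) Clearly $\mu_k\varrho=\varrho\mu_{k+1}$. Put $\nu=\nu(\Delta)$ and $\nu'=\nu(\Delta\mu_k)$. We must check that
\begin{equation}\label{eq:rot}
\delta^{\nu}\,c_k(\Delta)\,\delta^{-\nu'}=c_{k+1}(\Delta\varrho).
\end{equation}
If $(k,1)\notin\Delta$, then $\nu'=\nu$ and both sides equal $1$. Suppose that $(k,1)\in\Delta$, and that $\mu_k$ changes the rank of this token from $i$ to $j$. The map $\varrho$ adds $\nu$ to the rank of each marked token outside stack $4$. Also,
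\begin{equation}\label{eq:shift}
\delta^\nu\, b_i^{-1}b_j\,\delta^{-\nu}=b_{i+\nu}^{-1}b_{j+\nu}\qquad(1\le i\le j\le3-\nu),
\end{equation}
since the only case with $\nu>0$ and $i<j$ is the identity $\delta\sigma_1\delta^{-1}=\sigma_2$.

If $k\in\{0,1,2\}$, then $\nu'=\nu$ and \eqref{eq:rot} is \eqref{eq:shift}.

If $k=3$, then $j=3-\nu$ and $\nu'=\nu+1$. By \eqref{eq:shift}, the left side of \eqref{eq:rot} is $b_{i+\nu}^{-1}b_3\delta^{-1}=b_{i+\nu}^{-1}$. The right side is the label of a move from rank $i+\nu$ to rank $1$, which is the same.

If $k=4$, then $i=4-\nu$, $j=1$ and $\nu'=\nu-1$. The right side of \eqref{eq:rot} is the label of a move from rank $1$ to rank $\nu$. So we need $\delta^\nu b_{4-\nu}^{-1}\delta^{1-\nu}=b_\nu$. For $\nu=1,2,3$ this reads $\delta\delta^{-1}=1$, $\ \delta^2\sigma_1^{-1}\delta^{-1}=\delta\sigma_2^{-1}=\sigma_1$, and $\delta^3\delta^{-2}=\delta$.

2) The five moves carry one token through all the stacks and back to its place. Every other token also ends where it began, and the labels telescope to $1$.

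3) By 1) we may take $k=0$. The permutations $\mu_0$ and $\mu_2$ have disjoint supports. The label $c_0(\Delta)$ depends only on the part of $\Delta$ in stack $0$. The label $c_2(\Delta)$ depends only on the part of $\Delta$ in stack $2$ and on the total number of marked tokens in stacks $0$ and $1$. Hence $c_0(\Delta\mu_2)=c_0(\Delta)$ and $c_2(\Delta\mu_0)=c_2(\Delta)$. For $l\in\{0,2\}$, the label $c_l(\Delta)$ can be nontrivial only if stack $l$ contains at least two marked tokens. As $|\Delta|=3$, one of the two labels is trivial. So $m_0$ and $m_2$ commute. Finally, if $(i,j)\ne(0,0)$, then $\mu_0^i\mu_2^j$ moves some $3$-element subset of $\Omega$.
\end{proof}

\subsection{The commutators}

Let $\bar s_j=[m_0,m_1]^{m_1^j}$.

\begin{lemma}\label{le:swap}
For $j=1,2$ the permutation $\bar s_j$ acts on $\Delta$ by transposing $(2,j)$ and $(2,j+1)$. If both points lie in $\Delta$, its label is $\sigma_i$, where $i$ is the rank of $(2,j)$. Otherwise its label is $1$.
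\end{lemma}

\begin{proof}
Let $A$ and $B$ be the tokens at $(2,1)$ and $(2,2)$. The word
\[
\bar s_1=(m_1^{-1}m_0^{-1})\cdot m_1^{-1}\cdot(m_0m_1)\cdot m_1
\]
moves $A$ to stack $0$, then $B$ to stack $1$, then $A$ to stack $2$, and then $B$ to stack $2$. So it transposes $A$ and $B$. If at most one of them is marked, the labels telescope to $1$.

Suppose that both are marked. Before the moves, let $u$ be the number of marked tokens in stack $0$, and let $w$ be the number in stacks $0$ and $1$ together. Then $0\le u\le w\le1$, and $A$ has rank $w+1$. The four stages change the rank of the moved token as follows:
\[
w+1\to1,\qquad w+2\to u+2,\qquad 1\to w+2,\qquad u+1\to w+1 .
\]
The label is therefore
\[
b_{w+1}^{-1}\cdot b_{w+2}^{-1}b_{u+2}\cdot b_{w+2}\cdot b_{u+1}^{-1}b_{w+1}.
\]
For $(u,w)=(0,0)$ this is $\sigma_1$. For $(u,w)=(1,1)$ it is $\sigma_1^{-1}\delta=\sigma_2$. For $(u,w)=(0,1)$ it is
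\[
\sigma_1^{-1}\delta^{-1}\sigma_1\delta\sigma_1=\sigma_1^{-1}\sigma_2^{-1}\,\sigma_1\sigma_2\sigma_1=\sigma_2 .
\]
In every case it equals $\sigma_{w+1}$.

Next, $\bar s_2=m_1^{-1}\bar s_1m_1$ moves the top token of stack $2$ to stack $1$, transposes the next two tokens, and moves the first one back. The first and last labels are mutually inverse. The middle label is $1$ unless both transposed tokens are marked. If they are both marked, the first and last labels are $1$, because the top token is then either unmarked or of rank $1$ throughout. Moving the top token does not change the ranks of the transposed tokens. So the assertion for $j=2$ follows from that for $j=1$.
\end{proof}

Let $F'''$ be the third derived subgroup of $F$, and let $\Delta_0=\{(2,1),(2,2),(2,3)\}$.

\begin{lemma}\label{le:labels}
For every $r\in F$ and $\beta\in Q$ we have
\[
(\beta,\Delta_0)\,r(\bar s_1,\bar s_2)=(\beta\, r(\sigma_1,\sigma_2),\ \Delta_0).
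\]
If $r\in F'''$, then $r(\bar s_1,\bar s_2)$ fixes every pair $(\beta,\Delta)$ with $\Delta\ne\Delta_0$.
\end{lemma}

\begin{proof}
The first statement is immediate from Lemma \ref{le:swap}. Let $\Delta\ne\Delta_0$, so that $|\Delta\cap\Delta_0|\le2$. The group $F$ acts on the orbit of $\Delta$ through the symmetric group of $\Delta_0$, and hence $F''$ acts trivially on this orbit. The set $\Delta_0$ is an interval of $\Omega$, and the number of marked tokens preceding it is constant along the orbit. By Lemma \ref{le:swap}, all labels along the orbit lie in one cyclic subgroup of $Q$. So the label at $\Delta$ is a homomorphism from $F''$ to an abelian group, and it vanishes on $F'''$.
\end{proof}

\subsection{A homomorphism from $M_R$}

\begin{proposition}\label{pr:model}
Suppose that $r_k\in F'''$ and $r_k(\sigma_1,\sigma_2)=1$ in $Q$ for $k=1,\dots,n$. Then there is a homomorphism from the subgroup $\langle s_1,s_2\rangle$ of $M_R$ to $Q$ with $s_1\mapsto\sigma_1$ and $s_2\mapsto\sigma_2$.
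\end{proposition}

\begin{proof}
Let $H=\langle m_0,T\rangle\le\operatorname{Sym}(X)$. Put $\bar a=m_3$, $\bar\tau=T^3$ and $\bar a_i=\bar a^{\bar\tau^i}$. By Lemma \ref{le:moves} we have $\bar a_i=m_{3+3i}$, that is,
\[
(\bar a_{-2},\ \bar a_0,\ \bar a_2,\ \bar a_{-1},\ \bar a_1)=(m_2,\ m_3,\ m_4,\ m_0,\ m_1).
\]
The product of these five elements is $1$. By Lemma \ref{le:labels}, $r_k(\bar s_1,\bar s_2)=1$ for every $k$. Conjugating by powers of $m_1$ gives $\rho(m_0,m_1)=1$, and conjugating by $\bar\tau^{-1}$ gives $\rho(\bar a_{-2},\bar a_0)=1$. Thus the word \eqref{eq:V} vanishes at $\bar a,\bar\tau$.

To satisfy $W=1$ we need a suitable square root of $\bar a$. Let $K=\langle c,d\mid c^2d^2=1\rangle$ be the Klein bottle group. The element $c^2$ is central in $K$. The group $K$ acts on the plane by
\[
(\xi,\eta)\,c=(\xi+1,-\eta),\qquad(\xi,\eta)\,d=(\xi-1,1-\eta),
\]
and $c^2$ and $c^{-1}d$ act as the translations by $(2,0)$ and $(-2,1)$. So these two elements generate a free abelian group of rank two. By Lemma \ref{le:moves}, so do $\bar a_0$ and $\bar a_1$. Form the amalgam
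\[
H^+=H*_{\Z^2}K,\qquad \bar a_0=c^2,\quad \bar a_1=c^{-1}d,
\]
in which $H$ embeds.

Send $x\mapsto\bar\tau^{-1}c$ and $y\mapsto\bar\tau$. Then $yx\mapsto c$, $a\mapsto\bar a$ and $\tau\mapsto\bar\tau$. By \eqref{eq:W},
\[
W\mapsto c^{-1}d\cdot c\cdot c^{-1}d\cdot c^3=c^{-1}d^2c^3=1 .
\]
So we get a homomorphism $M_0\to H^+$. It kills \eqref{eq:V}, and hence factors through $M_R$. It sends $s_j$ to $\bar s_j$. Finally, the first statement of Lemma \ref{le:labels} gives a homomorphism $\langle\bar s_1,\bar s_2\rangle\to Q$ with $\bar s_j\mapsto\sigma_j$.
\end{proof}

\section{The word problem for two relations}\label{se:main}

We use the following theorem of Schupp \cite{Schupp}: \emph{every countable group embeds in a simple group generated by an element of order $2$ and an element of order $3$.}

\begin{proposition}\label{pr:extension}
For every finitely presented group $P$ there is a tuple $R$ such that $M_R$ contains a central extension of $P$.
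\end{proposition}

\begin{proof}
Let $P=\langle e_1,\dots,e_l\mid w_1,\dots,w_n\rangle$. Embed $P$ in a simple group $Q=\langle\alpha,\gamma\rangle$, where $\alpha$ has order $2$ and $\gamma$ has order $3$. Put $\sigma_1=\gamma^{-1}\alpha$ and $\sigma_2=\alpha\gamma^2$. Then $\sigma_1\sigma_2=\gamma$ and $\sigma_1\sigma_2\sigma_1=\alpha=\sigma_2\sigma_1\sigma_2$. In particular, $\sigma_1$ and $\sigma_2$ generate $Q$.

The group $Q$ is simple and non-abelian, hence perfect. So there are $v_1,\dots,v_l\in F'''$ with $v_i(\sigma_1,\sigma_2)=e_i$. Put $r_k=w_k(v_1,\dots,v_l)$ and $R=(r_1,\dots,r_n)$. This tuple satisfies the hypotheses of Proposition \ref{pr:model}.

Let $\widehat P\le M_R$ be generated by the elements $g_i=v_i(s_1,s_2)$. Proposition \ref{pr:model} gives an epimorphism $\widehat P\to P$ with $g_i\mapsto e_i$. Its kernel is the normal closure in $\widehat P$ of the elements $w_k(g_1,\dots,g_l)=r_k(s_1,s_2)$. These are central in $\widehat P\le E$ by Proposition \ref{pr:central}.
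\end{proof}

The central kernel is removed by a variant of the mitosis construction of Baumslag, Dyer and Heller \cite{BDH}.

\begin{lemma}\label{le:mitosis}
For every finitely presented group $G$ there is a finitely presented group $P$ such that $G$ embeds in every central extension of $P$.
\end{lemma}

\begin{proof}
For a finitely presented group $L$, the HNN extension
\[
L^\sharp=\langle L\times L,\ e\mid (g,1)^e=(g,g),\ g\in L\rangle
\]
is finitely presented and contains $L\times L$. We have $[(g,1),e]=(1,g)$, so $L$ embeds in the derived subgroup of $L^\sharp$.

Take $L=G^\sharp$ and $P=L^\sharp$, and let $\pi:\widehat P\to P$ be an epimorphism with central kernel. For $g\in L$ let $\hat g$ be a lift of $(g,1)$, and let $\hat e$ be a lift of $e$. Put $\lambda(g)=[\hat g,\hat e]$. This element does not depend on the lifts, and $\pi(\lambda(g))=(1,g)$. Moreover,
\[
\lambda(gh)=\lambda(g)^{\hat h}\,\lambda(h).
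\]
For fixed $g$, the map $h\mapsto[\lambda(g),\hat h]$ takes values in $\ker\pi$. It is therefore a homomorphism from $L$ to an abelian group, and vanishes on $[L,L]$. Hence $\lambda$ restricts to a homomorphism on $[L,L]$, which is injective because $\pi\circ\lambda$ is. As $G$ embeds in $[L,L]$, it embeds in $\widehat P$.
\end{proof}

\begin{theorem}\label{th:embedding}
For every finitely presented group $G$ there is a word $V\in\{x,y\}^*$ such that $G$ embeds in
\[
\Mon\langle x,y\mid (xy)^2(yx)(xy)^2(yx)^3=1,\ \ V=1\rangle .
\]
\end{theorem}

\begin{proof}
Choose $P$ by Lemma \ref{le:mitosis} and then $R$ by Proposition \ref{pr:extension}. Take $V=V_R$.
\end{proof}

\begin{theorem}\label{th:undecidable}
There is a monoid $M$ with two generators and two defining relations such that $\WP(M)$ is undecidable. It is even undecidable whether a given word represents the identity of $M$.
\end{theorem}

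\begin{proof}
By the Novikov--Boone theorem (see \cite{LS}) there is a finitely presented group $G$ with undecidable word problem. Embed it in a monoid $M$ as in Theorem \ref{th:embedding}. Fix words in $\{x,y\}^*$ representing the generators of $G$ and their inverses. Substituting these words reduces the word problem of $G$ to the question whether a word equals $1$ in $M$.
\end{proof}

Thue systems are sometimes required to have non-empty words on both sides of each relation. This does not affect the number of relations.

\begin{corollary}\label{co:semigroup}
There is a semigroup with three generators and two defining relations whose word problem is undecidable.
\end{corollary}

\begin{proof}
Let $M=\Mon\langle x,y\mid W=1,\ V=1\rangle$ be as in Theorem \ref{th:undecidable}. Define $\theta:\{x,y\}^*\to\{x,y,e\}^*$ by $\theta(x)=xe$ and $\theta(y)=ye$. Let $S$ be the semigroup generated by $x,y,e$ subject to
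\[
e\,\theta(W)=e,\qquad e\,\theta(V)=e .
\]
Applying one of these relations to a word $e\,\theta(u)$ gives a word $e\,\theta(u')$, where $u'$ is obtained from $u$ by inserting or deleting $W$ or $V$. Every such insertion or deletion arises in this way. Hence $e\,\theta(u)=e\,\theta(v)$ in $S$ if and only if $u=v$ in $M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adian} S.~I.~Adian, \emph{Defining relations and algorithmic problems for groups and semigroups}, Trudy Mat. Inst. Steklov. \textbf{85} (1966).

\bibitem{AD} S.~I.~Adian and V.~G.~Durnev, \emph{Decision problems for groups and semigroups}, Russian Math. Surveys \textbf{55} (2000), 207--296.

\bibitem{Baumslag} G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

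\bibitem{Borisov} V.~V.~Borisov, \emph{Simple examples of groups with unsolvable word problem}, Math. Notes \textbf{6} (1969), 768--775.

\bibitem{FGN} I.~Foniqi, R.~D.~Gray and C.-F.~Nyberg-Brodda, \emph{Membership problems for positive one-relator groups and one-relation monoids}, arXiv:2305.15672.

\bibitem{GLU} A.~Genevois, A.~Lonjou and C.~Urech, \emph{Asymptotically rigid mapping class groups I: Finiteness properties of braided Thompson's and Houghton's groups}, arXiv:2010.07225.

\bibitem{Gray} R.~D.~Gray, \emph{Undecidability of the word problem for one-relator inverse monoids via right-angled Artin subgroups of one-relator groups}, Invent. Math. \textbf{219} (2020), 987--1008.

\bibitem{Houghton} C.~H.~Houghton, \emph{The first cohomology of a group with permutation module coefficients}, Arch. Math. \textbf{31} (1978), 254--258.

\bibitem{KLR} M.~Kegel, S.~Y.~Li and Q.~Ren, \emph{Small undecidable groups and unrecognizable $4$-manifolds}, arXiv:2609.10461.

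\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{Mat} Yu.~V.~Matiyasevich, \emph{Simple examples of undecidable associative calculi}, Soviet Math. Dokl. \textbf{8} (1967), 555--557.

\bibitem{MS} Yu.~Matiyasevich and G.~S\'enizergues, \emph{Decision problems for semi-Thue systems with a few rules}, Theoret. Comput. Sci. \textbf{330} (2005), 145--169.

\bibitem{Mih} K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{MNU} A.~Myasnikov, A.~Nikolaev and A.~Ushakov, \emph{The Post correspondence problem in groups}, J. Group Theory \textbf{17} (2014), 991--1008.

\bibitem{NN} B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{NB} C.-F.~Nyberg-Brodda, \emph{The word problem for one-relation monoids: a survey}, Semigroup Forum \textbf{103} (2021), 297--355.

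\bibitem{PS} D.~Perrin and P.~Schupp, \emph{Sur les mono\"{\i}des \`a un relateur qui sont des groupes}, Theoret. Comput. Sci. \textbf{33} (1984), 331--334.

\bibitem{Schupp} P.~E.~Schupp, \emph{Embeddings into simple groups}, J. London Math. Soc. (2) \textbf{13} (1976), 90--94.

\end{thebibliography}

\end{document}
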